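# Positively curved exotic spheres with nearly maximal discrete symmetry rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n\in\{10,13,20,23,30,40,50\}$ we construct an exotic $n$-sphere which, for every prime $p\ge5$, has a metric of positive sectional curvature with an effective isometric $\mathbb Z_p^k$-action, where $k=[\frac{n+1}2]-2$. This is two less than the maximal symmetry rank. Consequently: (1) the $3/4$-maximal discrete rank theorems of Fang and Rong cannot be improved from homeomorphism to diffeomorphism, in even or in odd dimensions; (2) the codimension two theorem of Grove and Searle fails when the circle is replaced by $\mathbb Z_p$, however large $p$ is.

## 0. Introduction

A positively curved manifold with enough continuous symmetry is standard as a smooth manifold. Grove and Searle proved that a torus acting effectively and isometrically on a closed positively curved $n$-manifold has rank at most $[\frac{n+1}2]$. In the case of equality, the manifold is diffeomorphic to a sphere, a real or complex projective space, or a lens space. The same conclusion holds whenever an isometric circle action has a fixed point set of codimension two ([GS]). Wilking obtained a topological classification from about half of the maximal rank ([Wi]).

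Fang and Rong proposed to carry such theorems over from tori to elementary $p$-groups ([FR]). For primes that are large compared with the dimension, they showed that about $3/4$ of the maximal rank forces a simply connected manifold to be homeomorphic to a sphere or homotopy equivalent to a complex projective space. In odd dimensions they also assume a commuting circle action. For later work on small primes, see [KKS] and [AS].

The conclusions in [FR] are topological. Since $\mathbb Z_p^k$ becomes dense in $T^k$ as $p\to\infty$, one may expect smooth rigidity to return for large $p$. We show that it does not.

**Theorem A (Nearly Maximal Discrete Rank).** *Let $n\in\{10,13,20,23,30,40,50\}$. There is an exotic sphere $\Sigma^n$ which, for every prime $p\ge5$, admits a metric of positive sectional curvature with an effective isometric action of*
$$S^3\times\mathbb Z_p^{[\frac{n+1}2]-3}.$$
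*In particular, the discrete $p$-symmetry rank of this metric is at least $[\frac{n+1}2]-2$.*

**Corollary 0.1.** *In Theorems C and D of [FR], "homeomorphic to a sphere" cannot be replaced by "diffeomorphic to a sphere", whatever lower bound is imposed on $p$.*

**Corollary 0.2.** *For every prime $p\ge5$ there is a positively curved exotic $10$-sphere with an isometric $\mathbb Z_p$-action whose fixed point set has codimension two.*

By [GS], no positively curved metric on an exotic sphere admits such a circle action.

Theorem A follows from a construction that works in every dimension $n\ge8$. Let $G=S^3$ be the group of unit quaternions, and put
$$V=\mathbb H\oplus\operatorname{Im}\mathbb H\oplus\mathbb R^{n-7},\qquad K=S^3\times SO(n-7).$$
These two groups have commuting actions on $V$:
$$g(w,x,z)=(gw,gx\bar g,z),\qquad (a,A)(w,x,z)=(w\bar a,x,Az).\tag{0.3}$$
In Section 3 we associate a homotopy $n$-sphere $\Sigma(\alpha)$ to each $\alpha\in\pi_{n-4}(S^3)$.

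**Theorem B.** *Let $n\ge 8$ and $\alpha\in\pi_{n-4}(S^3)$. Let $\Gamma\subset K$ be a finite group whose order is prime to the order of $\alpha$. Then $\Sigma(\alpha)$ admits a metric of positive sectional curvature with an isometric $G\times\Gamma$-action. The action has a fixed point with isotropy representation $V$, and it is topologically conjugate to the linear action on the unit sphere $S(\mathbb R\oplus V)$.*

To identify these spheres, fix $\alpha_0\in\pi_6(S^3)$ of order three. Let $\beta_1$ generate the $3$-component of the stable stem $\pi^s_{10}$.

**Theorem C.** *Let $n\ge10$ and $y\in\pi_{n-4}(S^6)$. With a suitable framing, $\Sigma(\alpha_0\circ y)$ represents a class in $\pi_n^s$ with $3$-component $\pm\beta_1y$. In particular, it is exotic if $\beta_1y$ is not in the image of the $J$-homomorphism.*

**Remark 0.4.** Theorem A holds in every dimension where some $y$ satisfies the last condition. We verify this only in the dimensions listed. Our examples are topological spheres, so they do not settle Problems 0.1 and 0.2 of [FR]. They also leave the two highest ranks open:

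**Problem 0.5.** For large $p$, can a positively curved exotic $n$-sphere have discrete $p$-symmetry rank $[\frac{n+1}2]-1$ or $[\frac{n+1}2]$?

Let us describe the proof and its sources. The sphere $\Sigma(\alpha)$ consists of two discs, glued by a map that translates each $G$-orbit along itself. We obtain positive curvature by making these orbits very small, and this works no matter how rapidly the gluing map oscillates from orbit to orbit. Such a map can be made invariant under a finite group, by concentrating it near one orbit and repeating it at the translates of that orbit. This step has no analog for a torus.

Gluing maps of this kind go back to the Gromoll–Meyer sphere ([GM], [Du]). Their description by bundles with two commuting actions is due to Sperança, who used the $G$-representation in (0.3) to model exotic spheres of dimensions $8$ and $10$ ([Sp]). The computation behind Theorem C is a twisted form of the computation of the framed bordism class of $Sp(2)$ ([Sm]).

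The existence of positively curved exotic spheres is not new; see [Ex] for infinitely many even dimensions. The strategy of Section 2, which uses thin, concavely warped fibers over one disc and a long cone over the other, is also borrowed. We attribute it, from memory, to a 2026 preprint of Ouyang on the Gromoll–Meyer sphere. We prove in full the equivariant version that we need. Our contribution is to realize exotic classes by gluing maps with nearly maximal discrete symmetry.

Section 1 collects standard results. Section 2 constructs invariant metrics. Section 3 proves Theorem B, and Section 4 proves Theorems C and A and the corollaries.

## 1. Preliminaries

### a. Curvature

By O'Neill's formula, the base of a Riemannian submersion is positively curved if all horizontal planes of the total space are. We also use the following computation ([Pe]).

**Lemma 1.1.** *Let $S$ and $G$ be unit round spheres. The curvature operator of $dt^2+F(t)^2g_S+r(t)^2g_G$ acts on*
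$$\partial_t\wedge TS,\quad \Lambda^2TS,\quad \partial_t\wedge TG,\quad TS\wedge TG,\quad \Lambda^2TG$$
*by the respective scalars*
$$-\frac{F''}F,\quad \frac{1-F'^2}{F^2},\quad -\frac{r''}r,\quad -\frac{F'r'}{Fr},\quad \frac{1-r'^2}{r^2}.$$

### b. Homotopy groups of spheres

All framings are stable. A closed framed $n$-manifold represents an element of $\pi_n^s$, and the framings of the standard sphere represent exactly the image of $J:\pi_n(SO)\to\pi_n^s$ ([KM]). Left multiplication on $\mathbb H$ generates $\pi_3(SO)$. Its image $\nu$ under $J$ generates $\pi_3^s\cong\mathbb Z_{24}$. Let $\alpha_1$ generate the $3$-component of $\pi_3^s$.

**Theorem 1.2 (Toda;** see [To, Chapter XIII] and [Ra, Appendix A3]**).**

*(1.2.1) The stable class of $\alpha_0$ is $\pm\alpha_1$.*

*(1.2.2) Localized at $3$, the Toda bracket $\langle\alpha_1,\alpha_1,\alpha_1\rangle$ equals $\pm\beta_1$, with zero indeterminacy.*

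*(1.2.3) $\beta_1$ is the stable class of an element of $\pi_{15}(S^5)$.*

*(1.2.4) None of $\alpha_1\beta_1$, $\alpha_1\beta_1^2$ and $\beta_1^j$ $(1\le j\le5)$ lies in the image of $J$.*

### c. Twisted spheres

In this subsection and in Section 2, $\Gamma$ is any finite group and $V$ is any orthogonal representation of $G\times\Gamma$ of dimension at least three. Let $S$ and $D(V)$ be the unit sphere and the unit disc of $V$.

Call a smooth map $\theta:S\to G$ *admissible* if
$$\theta(g\gamma v)=g\theta(v)g^{-1}\qquad(g\in G,\ \gamma\in\Gamma,\ v\in S).$$
Then $\phi(v)=\theta(v)^{-1}v$ is a $G\times\Gamma$-equivariant diffeomorphism of $S$, with inverse $v\mapsto\theta(v)v$. Hence $G\times\Gamma$ acts smoothly on
$$\Sigma_\theta=D(V)\cup_\phi D(V).$$
Extending $\phi$ radially over one disc gives an equivariant homeomorphism between $\Sigma_\theta$ and $S(\mathbb R\oplus V)$.

Following [Sp], we write $\Sigma_\theta$ as a quotient. Let $B$ be the sphere with polar coordinates $(t,v)\in[0,L]\times S$. Form a principal $G$-bundle $P\to B$ from the charts $\{t<L\}\times G$ and $\{t>0\}\times G$, using the transition map
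$$(t,v,q)\mapsto(t,v,\theta(v)q).$$
The principal action is right multiplication on $q$, and $\Gamma$ acts on $v$. In addition,
$$g\star(t,v,q)=(t,gv,gq)$$
defines a free action on $P$ which commutes with both.

In either chart, $(t,q^{-1}v)$ are polar coordinates on $P/\star$. Since $(\theta(v)q)^{-1}v=\phi(q^{-1}v)$, we have
$$P/\star=\Sigma_\theta.\tag{1.3}$$
The principal action and the $\Gamma$-action induce the given $G\times\Gamma$-action on $\Sigma_\theta$.

## 2. Invariant metrics of positive curvature

**Proposition 2.1.** *For every admissible $\theta$, the manifold $\Sigma_\theta$ has a $G\times\Gamma$-invariant metric of positive sectional curvature.*

Let $\omega_0$ and $\omega_L$ be the flat connections $q^{-1}dq$ in the two charts of $P$. Fix a smooth function $\chi(t)$ which is $0$ for $t\le\pi/6$ and $1$ for $t\ge\pi/4$, and set $\omega=(1-\chi)\omega_0+\chi\omega_L$. We consider metrics
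$$g_P=dt^2+F(t)^2g_S+r(t)^2|\omega|^2,\tag{2.2}$$
where $L>\pi/2$ and $F(t)=\sin t$ on $[0,\pi/2]$. They are invariant under all three actions on $P$.

The bundle and the connection over the cap $\{t\le\pi/3\}$ do not depend on $L$ or on the rest of $F$. We treat this cap first.

**Lemma 2.3.** *There is a constant $\Lambda\ge4$, depending only on the connection over the cap, with the following property. For each $b_0\ge0$ and all sufficiently small $\epsilon>0$, the metric (2.2) with*
$$r=\epsilon+\epsilon^3(b_0+\Lambda\cos t)$$
*has positive sectional curvature over $\{t\le\pi/3\}$.*

*Proof.* Put $u=\log r$. Whatever $\Lambda$ and $b_0$ are, we take $\epsilon$ so small that $r\le2\epsilon$ and $\Lambda\epsilon^2\le1$. Since $\operatorname{Hess}(\cos t)=-\cos t\cdot g_B$, on the cap we have
$$|du|\le1,\qquad \tfrac14\Lambda\epsilon^2g_B\le-\frac{\operatorname{Hess}r}{r}\le g_B.\tag{2.4}$$

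Let $X_i$ be the horizontal lifts of a local orthonormal frame of $B$. Let $U_a$ be $r^{-1}$ times the fundamental fields of the quaternions $i,j,k$, and let $\Omega^a_{ij}$ be the components of the curvature of $\omega$. We sum over repeated indices, and $\varepsilon_{abc}$ denotes the alternating symbol. The brackets are
$$[X_i,X_j]^{\rm vert}=-r\Omega_{ij}^aU_a,\qquad[X_i,U_a]=-u_iU_a,\qquad[U_a,U_b]=2r^{-1}\varepsilon_{abc}U_c.$$
The Koszul formula gives
$$\begin{aligned}
\nabla_{X_i}X_j&=\nabla^B_{X_i}X_j-\tfrac r2\Omega^a_{ij}U_a,&
\nabla_{X_i}U_a&=\tfrac r2\Omega^a_{ij}X_j,\\
\nabla_{U_a}X_i&=\tfrac r2\Omega^a_{ij}X_j+u_iU_a,&
\nabla_{U_a}U_b&=r^{-1}\varepsilon_{abc}U_c-\delta_{ab}\nabla u.
\end{aligned}$$
Equivariance of $\Omega$ gives $U_a(\Omega^b_{ij})=2r^{-1}\varepsilon_{abc}\Omega^c_{ij}$. At a point where the frame of $B$ has vanishing covariant derivative, we obtain
$$\begin{aligned}
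\langle R(X_i,X_j)X_k,U_a\rangle&=-\tfrac12X_i(r\Omega^a_{jk})+\tfrac12X_j(r\Omega^a_{ik})+ru_k\Omega^a_{ij},\\
\langle R(X_i,U_a)U_b,X_j\rangle&=-\delta_{ab}\frac{(\operatorname{Hess}r)_{ij}}r+\tfrac{r^2}4\Omega^b_{ik}\Omega^a_{jk}-\tfrac12\varepsilon_{abc}\Omega^c_{ij},\\
\langle R(U_a,U_b)U_c,X_j\rangle&=\tfrac r2u_i\big(\delta_{ac}\Omega^b_{ij}-\delta_{bc}\Omega^a_{ij}\big).
\end{aligned}$$

Combine these formulas with (2.4), O'Neill's formula, the Gauss equation and the first Bianchi identity. This yields the following estimates, with implied constants independent of $\Lambda$ and $b_0$.

- Horizontal planes have curvature $1-O(\epsilon^2)$.
- Vertical planes have curvature $r^{-2}-|du|^2\ge\frac1{4\epsilon^2}-1$.
- A plane spanned by a horizontal and a vertical vector has curvature at least $\frac14\Lambda\epsilon^2$.
- Components of $R$ with one or three vertical entries are $O(\epsilon)$, and those with two are $O(1)$.

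Given any plane, diagonalize on it the squared length of the horizontal projection. This gives an orthonormal basis $Y_1+W_1$, $Y_2+W_2$, where $Y_1\perp Y_2$ are horizontal and $W_1\perp W_2$ are vertical. Put
$$a=|Y_1||Y_2|,\qquad b=|W_1||W_2|,\qquad m^2=|Y_1|^2|W_2|^2+|Y_2|^2|W_1|^2,$$
so that $a^2+b^2+m^2=1$.

In the expansion of the sectional curvature, each cross term with two vertical entries contains all of $Y_1,Y_2,W_1,W_2$, and is therefore $O(ab)$. Hence, for a constant $C$ depending only on the connection,
$$\sec\ \ge\ (1-C\epsilon^2)a^2+\Big(\frac1{4\epsilon^2}-1\Big)b^2+\frac\Lambda4\epsilon^2m^2-Cab-C\epsilon(a+b)m.$$
Moreover,
$$Cab+C\epsilon(a+b)m\le\tfrac12a^2+\big(C^2+\tfrac14\big)b^2+2C^2\epsilon^2m^2.$$
Thus $\Lambda=8C^2+4$ works. $\square$

Over the rest of $B$ the function $r$ cannot remain concave. The next lemma says that this does no harm to the quotient if $F$ decreases slowly enough. Fix $c\ge1$ such that $|\xi v|\le c|\xi|$ for all $v\in S$ and all $\xi$ in the Lie algebra of $G$. Write $f_+=\max(f,0)$.

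**Lemma 2.5.** *Suppose that at some $t\in[\pi/4,L)$ we have $|r'|\le1$ and*
$$-\frac{F''}F>\frac{c^2F^2}{r^3}(r'')_+,\qquad \frac{1-F'^2}{F^2}>\frac{2c^2F}{r^3}(F'r')_+.\tag{2.6}$$
*Then every plane over $t$ which is orthogonal to the $\star$-orbit has positive curvature.*

*Proof.* In the chart $\{t>0\}\times G$, the metric for $t\ge\pi/4$ is that of Lemma 1.1. At $(t,v,q)$, a vector $\tau\partial_t+X+W$ with $X\in T_vS$ and $W\in T_qG$ is orthogonal to the $\star$-orbit exactly when
$$F^2g_S(X,\xi v)+r^2g_G(W,\xi q)=0\quad\text{for all }\xi.$$
Thus $W=AX$ for a linear map $A$, and $\|A\|\le cF/r$ with respect to $g_P$.

Let $\tau_i\partial_t+X_i+AX_i$, $i=1,2$, be an orthonormal basis of the plane, and put $Z=\tau_1X_2-\tau_2X_1$. The five components of its bivector, in the order of Lemma 1.1, are
$$\partial_t\wedge Z,\quad X_1\wedge X_2,\quad\partial_t\wedge AZ,\quad X_1\wedge AX_2-X_2\wedge AX_1,\quad AX_1\wedge AX_2.$$
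The third has squared norm at most $\|A\|^2|Z|^2$, and the fourth has squared norm at most $2\|A\|^2|X_1\wedge X_2|^2$. The fifth contributes non-negatively to the curvature. Hence
$$\sec\ge\Big(-\frac{F''}F-\frac{c^2F^2}{r^3}(r'')_+\Big)|Z|^2+\Big(\frac{1-F'^2}{F^2}-\frac{2c^2F}{r^3}(F'r')_+\Big)|X_1\wedge X_2|^2.$$
The plane projects injectively to $TB$, so $Z$ and $X_1\wedge X_2$ do not both vanish. $\square$

*Proof of Proposition 2.1.* Take $\Lambda$ from Lemma 2.3 and put $\eta=(2c^2\Lambda)^{-1}$. Choose a smooth function $h:[0,1]\to[0,1]$ with
$$h(0)=1,\qquad h'<0,\qquad h(\eta)<\eta^2,\qquad h(s)=1-s\ \text{ near }s=1.$$
Then $s\sqrt{h(s)}<\eta$ for all $s$.

Continue $F=\sin t$ beyond $\pi/2$ as the solution of $F''=Fh'(F^2)$. The continuation is smooth and satisfies $F'^2=h(F^2)$. It reaches zero at a finite time, which we take as $L$. There $F'(L)=-1$, and $F$ is odd about $L$ because the equation is odd in $F$. Thus $dt^2+F^2g_S$ is a smooth metric of positive curvature on $B$, and
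$$2c^2\Lambda F^2|F'|<1\quad\text{on }[\pi/2,L].\tag{2.7}$$

Define $\psi$ and $r$ by
$$\psi'=-\Lambda\frac{1-F'^2}F,\qquad\psi(L)=0,\qquad r=\epsilon+\epsilon^3\psi.$$
On $[0,\pi/2]$ we have $\psi=b_0+\Lambda\cos t$ with $b_0=\psi(\pi/2)\ge0$. Near $L$, the function $\psi'$ is $F$ times a smooth function of $F^2$, so $\psi$ is even about $L$. Hence $r$ is a smooth function on $B$, and $r\ge\epsilon$. Choose $\epsilon$ so small that Lemma 2.3 applies and $|r'|\le1$ everywhere.

We now check (2.6). On $[\pi/4,\pi/2]$ both right-hand sides vanish. On $[\pi/2,L)$ we have $F'\le0$, and therefore
$$\psi''=\frac{2\Lambda F'F''}F+\frac{\Lambda F'(1-F'^2)}{F^2}\le2\Lambda|F'|\Big(-\frac{F''}F\Big),\qquad F'\psi'=\Lambda|F'|\frac{1-F'^2}F.$$
Since $\epsilon^3/r^3\le1$, each right-hand side of (2.6) is at most $2c^2\Lambda F^2|F'|$ times the corresponding left-hand side. So (2.6) follows from (2.7).

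Over the pole $t=L$, the $\star$-orbit is the fiber of $P$. The planes orthogonal to it are tangent to the totally geodesic slices $q=\text{const}$, which are locally isometric to $B$.

Thus every plane orthogonal to a $\star$-orbit has positive curvature. The proposition follows from (1.3) and O'Neill's formula. $\square$

## 3. Proof of Theorem B

We return to the representation (0.3). Let $D$ be the open unit ball in $\operatorname{Im}\mathbb H\oplus\mathbb R^{n-7}=\mathbb R^{n-4}$. For $d\in D$ put $\sigma(d)=(\sqrt{1-|d|^2},d)\in S$. The map $(g,d)\mapsto g\sigma(d)$ identifies $G\times D$ with the open subset $\{w\ne0\}$ of $S$.

Represent $\alpha\in\pi_{n-4}(S^3)$ by a smooth map $f:D\to G$ equal to $1$ outside a compact set. Define
$$\theta_f(g\sigma(d))=gf(d)g^{-1},\qquad\theta_f=1\ \text{ on }\{w=0\}.$$
This map is smooth and $G$-equivariant. In the coordinates $(g,d)$, its gluing map is
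$$\phi(g,d)=(gf(d)^{-1},d).\tag{3.1}$$
A compactly supported homotopy of $f$ gives an isotopy of $\phi$. So the diffeomorphism type of $\Sigma_{\theta_f}$ depends only on $\alpha$, and we denote it by $\Sigma(\alpha)$.

An element $k=(a,A)\in K$ acts on $D$ by $k(x,z)=(ax\bar a,Az)$, and
$$k\cdot g\sigma(d)=g\bar a\,\sigma(kd).$$
Hence $\theta_f$ is $k$-invariant exactly when $kf=f$, where
$$(kf)(d)=af(k^{-1}d)\bar a.$$
The action on $D$ and the action on maps both factor through $\bar K=SO(3)\times SO(n-7)$.

**Lemma 3.2.** *If $|\Gamma|$ is prime to the order of $\alpha$, then $\alpha$ has a representative $f$ with $kf=f$ for all $k\in\Gamma$.*

*Proof.* The image $\bar\Gamma$ of $\Gamma$ in $\bar K$ is a finite group acting linearly and effectively on $D$. So there is a small closed ball $D_0\subset D$ whose $\bar\Gamma$-translates are pairwise disjoint.

Choose an integer $l$ with $l|\bar\Gamma|\alpha=\alpha$, and represent $l\alpha$ by a map $f_0$ equal to $1$ outside $D_0$. The maps $kf_0$, $k\in\bar\Gamma$, have disjoint supports. Their pointwise product
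$$f=\prod_{k\in\bar\Gamma}kf_0$$
is therefore independent of the order of the factors, and it is $\bar\Gamma$-invariant. Since $\bar K$ is connected, each $kf_0$ represents $l\alpha$. Hence $f$ represents $l|\bar\Gamma|\alpha=\alpha$. $\square$

*Proof of Theorem B.* For $f$ as in Lemma 3.2, the map $\theta_f$ is admissible for $G\times\Gamma$. Proposition 2.1 gives the metric. The centers of the two discs are fixed points with isotropy representation $V$, and the topological conjugacy was given in Section 1c. $\square$

## 4. Proofs of Theorems C and A

By a *$V$-framing* of a $G$-manifold $X$ we mean an equivariant isomorphism between $TX$ and $X\times V$, after adding summands with trivial $G$-action. Forgetting the action, it is a framing. The sphere $S^n=S(\mathbb R\oplus V)$ has a standard $V$-framing, which bounds.

Suppose that the action on $X$ is free, with quotient $Q$. The tangent bundle along the orbits is $X\times\operatorname{Im}\mathbb H$, with the adjoint action. Cancelling this summand of $V$, we see that $V$-framings correspond, up to homotopy, to stable isomorphisms
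$$TQ\cong X\times_G\mathbb H.\tag{4.1}$$

Let $\mathcal H\to S^4$ be the Hopf $4$-plane bundle. Consider the bordism theory of closed manifolds $Q$ with a map $\kappa:Q\to S^4$ and a stable isomorphism $TQ\cong\kappa^*\mathcal H$, graded by $\dim Q+3$. By the Pontryagin–Thom theorem it is represented by the threefold suspension of the Thom spectrum of $\mathbb R^4-\mathcal H$, which is
$$T=S^3\cup_{\pm\nu}e^7.$$

To such a $Q$ assign the principal $G$-bundle $\kappa^*S^7$, framed by (4.1). This is a natural transformation from this homology theory to framed bordism. It is therefore induced by a stable map
$$\tau:T\to S^0,$$
the twisted $S^3$-transfer.

**Lemma 4.2.** *The restriction of $\tau$ to the bottom cell $S^3$ is $\pm2\nu$.*

*Proof.* This restriction is the class of $G$ with a $V$-framing. For any representation $\rho$ of $G$, an equivariant framing of $G$ modeled on $\rho$ differs from the left invariant framing by the map $\rho:G\to SO$. With a fixed sign convention, its class is $x_0+J[\rho]$, where $x_0$ is the class of the left invariant framing.

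For $\rho=\mathbb H$ this is the framing of $G$ as the boundary of the unit ball, so $x_0=-\nu$. Conjugation on $\mathbb H$ is the pointwise product of the representations $w\mapsto gw$ and $w\mapsto w\bar g$, which are isomorphic. Hence $[\operatorname{Im}\mathbb H]=2[\mathbb H]$ and $[V]=3[\mathbb H]$ in $\pi_3(SO)$. The class in question is $-\nu+3\nu$. $\square$

Let $\kappa_0:S^7\to S^4$ be the suspension of $\alpha_0$. Since $\pi_6(SO)=0$, we can fix a stable trivialization of $\kappa_0^*\mathcal H$. Together with the standard framing of $S^7$, it defines a class $e\in\pi_{10}(T)$.

**Lemma 4.3.** *The $3$-component of $\tau_*e$ is $\pm\beta_1$.*

*Proof.* The image of $e$ under the collapse $T\to S^7$ is the framed preimage under $\kappa_0$ of a regular value. Choose this value in an open hemisphere of $S^4$. Since $\kappa_0$ is a suspension, the preimage of that hemisphere is an open hemisphere of $S^7$.

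Over this contractible set, our trivialization of $\kappa_0^*\mathcal H$ agrees, up to homotopy and orientation, with one pulled back from the hemisphere of $S^4$. So the preimage carries its usual Pontryagin framing. By (1.2.1), the image of $e$ is $\pm\alpha_1$.

Thus $e:S^{10}\to S^3\cup_{\pm\nu}e^7$ is a coextension of $\pm\alpha_1$, while $\tau$ is an extension of $\pm2\nu$ by Lemma 4.2. By the definition of the Toda bracket,
$$\tau_*e\in\pm\langle2\nu,\nu,\alpha_1\rangle.$$
Localized at $3$, both $\nu$ and $2\nu$ become $\pm\alpha_1$. Now apply (1.2.2). $\square$

*Proof of Theorem C.* Let $f$ represent $\alpha=\alpha_0\circ y$, and let $D'\subset D$ be a closed ball containing the support of $f$ in its interior. In a collar of the equator $S\subset S^n$, consider $U=G\times D'\times[-1,1]$, with its corners rounded.

By (3.1), $\Sigma(\alpha)$ is obtained from $S^n$ by replacing $U$ with a manifold $U'$, in which the two halves of $U$ are reglued by $(g,d)\mapsto(gf(d)^{-1},d)$. Hence
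$$E=U\cup_\partial U'$$
is a principal $G$-bundle over $S^{n-3}$ with clutching class $\pm\alpha$. For a suitable orientation of its base, it is the pullback of the Hopf bundle by $\kappa_0\circ y'$, where $y':S^{n-3}\to S^7$ is the suspension of $y$.

Pull back the trivialization of $\kappa_0^*\mathcal H$ by $y'$, and use the standard framing of $S^{n-3}$. By (4.1), this gives a $V$-framing of $E$. The corresponding class in $\pi_n(T)$ is $\pm e\circ y$, so
$$[E]=\pm(\tau_*e)\,y\in\pi_n^s.\tag{4.4}$$

Since $U/G$ is a disc, any two $V$-framings of $U$ are homotopic up to orientation. Attach $U\times[0,1]$ to one end of $(S^n\sqcup E)\times[0,1]$, along the two copies of $U$. After reversing the framing of $E$ if necessary, the framings extend over the resulting bordism. Its new boundary component is
$$(S^n\setminus U)\cup(E\setminus U)=\Sigma(\alpha).$$
So $\Sigma(\alpha)$ has a framing representing $\pm[E]$. The theorem follows from (4.4), Lemma 4.3 and Section 1b. $\square$

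*Proof of Theorem A.* By (1.2.1) and (1.2.3), both $\alpha_1$ and $\beta_1$ are represented on every sphere of dimension at least five. Composing such representatives, we obtain classes $y\in\pi_{n-4}(S^6)$ with the following stable values.

| $n$ | 10 | 13 | 20 | 23 | 30 | 40 | 50 |
|---|---|---|---|---|---|---|---|
| $y$ | $1$ | $\alpha_1$ | $\beta_1$ | $\alpha_1\beta_1$ | $\beta_1^2$ | $\beta_1^3$ | $\beta_1^4$ |

Put $\Sigma^n=\Sigma(\alpha_0\circ y)$. It is exotic by Theorem C and (1.2.4). Since $S^3$ is a group, $3(\alpha_0\circ y)=(3\alpha_0)\circ y=0$. Thus Theorem B applies to every finite subgroup of $K$ of order prime to three.

For $p\ge5$, take the $p$-torsion subgroup of a maximal torus of $K$:
$$\Gamma=\mathbb Z_p\times\mathbb Z_p^{[\frac{n-7}2]}\cong\mathbb Z_p^{[\frac{n+1}2]-3}.$$
The only nontrivial element of $G\times K$ acting trivially on $V$ is $(-1,(-1,I))$, and it does not lie in $G\times\Gamma$. So the action is effective. A subgroup $\mathbb Z_p\subset G$ raises the rank to $[\frac{n+1}2]-2$. $\square$

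*Proof of Corollary 0.1.* In dimensions $30$, $40$ and $50$, Theorem C of [FR] requires rank $12$, $16$ and $20$. Theorem A provides rank $13$, $18$ and $23$. In dimension $23$, Theorem D of [FR] requires an action of $S^1\times\mathbb Z_p^9$, and Theorem A provides an action of $S^3\times\mathbb Z_p^9$. $\square$

*Proof of Corollary 0.2.* Take $n=10$ and the subgroup $\mathbb Z_p\subset SO(2)\subset SO(n-7)$. Its fixed subspace in $V$ has codimension two. The action is linear on both discs of $\Sigma^{10}$, so its fixed point set has codimension two as well. $\square$
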